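# Erdős's conjecture on 3-uniform hypergraphs of large chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $r$, a 3-uniform hypergraph that is not $r$-colourable has at least $\binom{2r+1}{3}$ edges, and that the complete hypergraph is the only extremal example. This settles the last open case of a 1979 conjecture of Erdős.

## 1. Introduction

A *$k$-graph* is a $k$-uniform hypergraph. A vertex set is *independent* if it contains no edge, and a *clique* if all its $k$-subsets are edges. The chromatic number $\chi(H)$ is the least number of independent sets covering $V(H)$. Let $m(k,r)$ be the least number of edges in a $k$-graph with $\chi>r$.

It is classical that $m(2,r)=\binom{r+1}{2}$. Erdős [5] conjectured that complete hypergraphs are optimal for every $k$ once $r$ is large:
$$m(k,r)=\binom{(k-1)r+1}{k}\qquad(r\ge r_0(k)).$$
Alon [1] disproved this for large $k$ using Turán systems. That approach gives counterexamples for every $k\ge4$ (see [4]).

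The case $k=3$ remained open [3, 4]. Here the conjectured value is $(\frac43+o(1))r^3$, and the following was known.

- Alon [1] proved $m(3,r)\ge(\frac8{27}-o(1))r^3$.
- Cherkashin and Petrov [4] proved that $m(3,r)/r^3$ converges.
- Cherkashin [3] proved that the limit is at least $4/e^2\approx0.54$. To my knowledge this is the best previous bound.

We prove the conjecture in a stronger form.

**Theorem 1.** For every $\varepsilon>0$ and all sufficiently large $r$, every 3-graph $H$ with
$$\chi(H)>r\qquad\text{and}\qquad e(H)\le\binom{2r+1}{3}+(2-\varepsilon)r^2$$
contains a clique on $2r+1$ vertices. In particular, $m(3,r)=\binom{2r+1}{3}$ for all large $r$, and the extremal 3-graph is unique up to isolated vertices.

Some restriction on $r$ is necessary, since the Fano plane has 7 edges and is not 2-colourable.

The constant 2 is best possible. Delete the edges $123,345,561$ from the complete 3-graph on $2r+2$ vertices. The result has $\binom{2r+1}{3}+2r^2+r-3$ edges and no clique on $2r+1$ vertices. It is not $r$-colourable, because it has neither an independent 4-set nor two disjoint independent triples.

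Let $W(H)$ be the largest number of edges of $H$ met by one independent set. The main step is the following.

**Theorem 2.** For every $\eta>0$ there are $\delta>0$ and $m_0$ such that every 3-graph $H$ with $m\ge m_0$ edges either satisfies $W(H)\ge(1+\delta)(6m)^{2/3}$ or contains a clique on at least $(1-\eta)(6m)^{1/3}$ vertices.

Two vertices of a $k$-vertex clique meet $(k-2)^2$ of its edges. Hence Theorem 2 gives the asymptotically sharp inequality
$$W(H)\ge(1-o(1))(6e(H))^{2/3}.\tag{1}$$

**Method and credit.** The plan has parallels in Zhu's work on asymmetric list colouring [9]. Zhu expresses a colouring threshold through a scale-invariant ratio, and recasts it as the problem of finding one independent set that meets a given family of sets. He then bounds the ratio by separating the vertices of high degree and building the independent set in random order.

Here the family is the edge set itself, and the ratio is $e(H)/W(H)^{3/2}$. To reach its sharp value $1/6$ we must exploit the high-degree vertices, whereas Zhu deletes them. If there are many, we start the independent set with two of them (Section 3). If there are few, we let them displace vertices of lower degree (Section 4).

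The basic random-order rule is the one behind the Caro–Tuza bound [2, 8]. We use Harris's correlation inequality [6] and the following result.

**Theorem (Sah, Sawhney, Stoner and Zhao [7]).** For every graph $G$ and every $y>0$,
$$\sum_{I\text{ independent in }G}y^{|I|}\ \ge\prod_{u\in V(G)}\bigl(1+(\deg u+1)y\bigr)^{1/(\deg u+1)}.\tag{2}$$

**Notation.** Write $d(v)$ for the degree of $v$, and $d(I)=\sum_{v\in I}d(v)$. Let $c(u,v)$ be the number of edges containing both $u$ and $v$, with $c(v,v)=0$. Thus $\sum_u c(u,v)=2d(v)$. The *link* of $v$ is the graph of pairs that form an edge with $v$. We twice use the tangent-line inequality
$$e^{-y}\ge q(1-\log q-y)\qquad(q>0).\tag{3}$$

## 2. Setting up the proof of Theorem 2

Suppose Theorem 2 fails for some $\eta>0$. Then there is a sequence of 3-graphs with $n_0=(6e(H))^{1/3}\to\infty$, with $W(H)\le(1+o(1))n_0^2$, and with all cliques smaller than $(1-\eta)n_0$. Asymptotic notation in Sections 2–4 refers to this sequence.

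**Lemma 3.** After passing to induced subhypergraphs, we can choose real numbers $n=(1+o(1))n_0$ such that:

- (a) $e(H)=(1+o(1))n^3/6$ and $W(H)\le n^2$;
- (b) $n/2\le d(v)\le n^2/2$ for every vertex $v$;
- (c) $\sum_v\sqrt{d(v)}=O(n^2)$ and $|V(H)|=O(n^{3/2})$;
- (d) $d(I)\le n^2$ for every independent set $I$ with $|I|\le4$.

*Proof.* Discard isolated vertices and put $S=\sum_v\sqrt{d(v)}$. Select each vertex independently with probability $d(v)^{-1/2}$. From each fully selected edge remove a vertex of least degree.

An edge with degrees $d_1\le d_2\le d_3$ causes an expected loss in degree sum of at most
$$\frac{d_1}{\sqrt{d_1d_2d_3}}\le d_3^{-1/2}\le\frac13\sum_{i=1}^3 d_i^{-1/2}.$$
These losses total at most $S/3$, so some independent set has degree sum at least $2S/3$. Each edge has at most two vertices in that set. Hence $S\le3W(H)=O(n_0^2)$.

Delete all vertices of degree less than $n_0$. This loses at most $\sqrt{n_0}\,S=o(n_0^3)$ edges and leaves $N=O(n_0^{3/2})$ vertices. Put $n^2=\max(n_0^2,W(H))+6N$. Codegrees are now at most $N$, so (d) holds.

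Delete one vertex of maximum degree. By (d) applied to pairs, all remaining degrees are at most $n^2/2$. Finally, repeatedly delete vertices of degree less than $n_0$. These last two steps lose at most $n^2+Nn_0=o(n^3)$ edges. Deleting vertices increases neither $S$ nor $W$, and it preserves (d). ∎

Call $v$ *heavy* if $d(v)>n^2/3$, and let $U$ be the set of heavy vertices. By (d), $U$ is a clique. Passing to a subsequence, assume
$$|U|/n\to a<1.$$
Section 3 rules out $a\ge0.52$, and Section 4 rules out $a<0.52$.

Give the vertices independent exponential *arrival times* $\tau_v$ of mean 1.

**Lemma 4.** Fix $K>0$, and let $J$ be a set of at most two vertices. If $I$ is a random independent set contained in $J\cup\{v:\tau_v\le K/\sqrt{d(v)}\}$, then
$$\mathbb E\,d(I)\le n^2+O_K(n^{3/2}).$$

*Proof.* We have $d(I)\le W(H)+\sum_{\{u,v\}\subseteq I}c(u,v)$. The event $\tau_v\le K/\sqrt{d(v)}$ has probability at most $K/\sqrt{d(v)}\le p_0:=K\sqrt{2/n}$. Splitting pairs according to their intersection with $J$, the expected codegree sum is at most
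$$|V(H)|+2n^2p_0+2Kp_0\sum_v\sqrt{d(v)}=O_K(n^{3/2}).\qquad∎$$

## 3. Many heavy vertices: $0.52\le a<1$

Put $x_v=d(v)/n^2$. Choose a uniformly random pair $J=\{u,v\}\subseteq U$, and set
$$g_J=1-x_u-x_v\in[0,1/3].$$
Passing to a subsequence, assume that $\mathbb E g_J\to g$. Assume also that, for $i=1,2,3$, there are $(e_i+o(1))n^3$ edges with exactly $i$ vertices outside $U$. Counting edges and degrees gives
$$e_1+e_2+e_3=\frac{1-a^3}{6},\qquad 2e_1+e_2=\frac{a(1-a^2-g)}2,\tag{4}$$
and therefore
$$M:=e_1+2e_2+3e_3=\frac{1-a+ag}{2}.\tag{5}$$

### 3.1. Extending the pair

Fix $J$, and define:

- $Y$, the set of $z\notin J$ for which $J\cup\{z\}$ is independent;
- $G$, the graph on $Y$ formed by the pairs in the link of $u$ or of $v$;
- $F$, the set of edges of $H$ inside $Y$ that contain no edge of $G$.

Then $Y\cap U=\emptyset$, and Lemma 3(d) gives $x_z\le g_J$ for $z\in Y$. If $z,z'$ lie in an edge of $F$, then $J\cup\{z,z'\}$ is independent, so $x_z+x_{z'}\le g_J$. Thus an edge of $G$ has total weight at most $2g_J$, and an edge of $F$ has total weight at most $3g_J/2$.

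Keep $z\in Y$ if $\tau_z\le6/n$ and $z$ is not the last vertex to arrive in any edge of $G$ or $F$. The kept vertices, together with $J$, form an independent set.

Given $\tau_z=s\le6/n$, Harris's inequality shows that $z$ is kept with probability at least
$$e^{-s\deg_Gz}\bigl(1-(1-e^{-s})^2\bigr)^{\deg_Fz}\ge\exp(-s\deg_Gz-s^2\deg_Fz).$$
The last step holds because, with $p=1-e^{-s}$, the derivative of $\log(1-p^2)$ with respect to $s$ is $-2p/(1+p)\ge-2s$.

Applying (3) with $q=(1-t/6)^4$ gives, for $\beta,\gamma\ge0$,
$$\int_0^6e^{-\beta t-\gamma t^2}\,dt\ge\frac{54}{25}-\frac65\beta-\frac{72}{35}\gamma.$$
The density of $\tau_z$ is $1-o(1)$ on $[0,6/n]$. Hence Lemma 4 gives, uniformly in $J$,
$$g_J+o(1)\ge\frac{2.16}{n}\sum_{z\in Y}x_z-2.4\,g_J\frac{e(G)}{n^2}-3.09\,g_J\frac{|F|}{n^3}.\tag{6}$$

We now average over $J$. The expected number of vertices outside $U\cup Y$ is $(2e_1/a^2+o(1))n$, and each has weight at most $1/3$. Therefore
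$$\mathbb E\,\frac1n\sum_{z\in Y}x_z\ge M-\frac{2e_1}{3a^2}-o(1).$$

For $u\in U$, let $\ell_un^2$ be the number of edges through $u$ whose other two vertices lie outside $U$. Then $e(G)/n^2\le\ell_u+\ell_v$, and the mean of $\ell_u$ tends to $e_2/a$.

Also $g_J=s_u+s_v$, where $s_u=\frac12-x_u\in[0,\frac16]$ has mean tending to $g/2$. Since $u$ and $v$ are asymptotically independent,
$$\mathbb E\bigl[g_J(\ell_u+\ell_v)\bigr]=2\mathbb E[s_u\ell_u]+2\mathbb E[s_v\ell_u]\le\Bigl(\frac13+g\Bigr)\frac{e_2}{a}+o(1).$$

Finally, $|F|\le(e_3+o(1))n^3$. Thus (6) implies $D\le0$, where
$$D=2.16\Bigl(M-\frac{2e_1}{3a^2}\Bigr)-2.4\Bigl(\frac13+g\Bigr)\frac{e_2}{a}-g(1+3.09e_3).$$

### 3.2. In fact $D>0$

**Suppose $0.7\le a<1$.** Use $g\le1/3$ in the products $ge_2$ and $ge_3$. For the remaining occurrence of $g$, use $g=1-a^2-(4e_1+2e_2)/a$. This gives
$$D\ge\Bigl(2.16+\frac4a-\frac{1.44}{a^2}\Bigr)e_1+\Bigl(4.32+\frac{0.4}{a}\Bigr)e_2+5.45e_3-(1-a^2).$$
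All three coefficients are at least $4.72$. For the first, use concavity in $1/a$ and check the endpoints. By (4),
$$D\ge\frac{1-a}{6}\bigl(4.72a^2-1.28(1+a)\bigr)>0.$$

**Suppose $0.52\le a\le0.7$.** Fix $a$ and $g$, and eliminate $e_3$ using (5). Then $D$ is affine on the segment
$$e_1,e_2\ge0,\qquad 2e_1+e_2=a(1-a^2-g)/2.$$
It suffices to check both endpoints, where we allow $e_3$ to be negative.

At the endpoint $e_2=0$, the value of $D$ is a concave quadratic in $g$. For $g=0$ it equals $0.36(1-a)(2a-1)/a>0$. For $g=1/3$ it equals
$$2.16\Bigl(\frac12-\frac a6-\frac1{9a}\Bigr)-\frac13\Bigl(1+1.03\Bigl(\frac12-\frac a2+\frac{a^3}4\Bigr)\Bigr).$$
This increases with $a$ while $a^2<2/3$. At $a=0.52$ it exceeds $0.4312-0.4279>0$.

At the endpoint $e_1=0$,
$$D=0.68-1.08a+0.4a^2+(-2.315+2.625a+1.2a^2-1.03a^3)g+(1.2-1.545a)g^2.$$
For $0\le g\le1/3$,
$$\partial D/\partial g\le-1.515+1.595a+1.2a^2-1.03a^3<0,$$
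since the right side increases on $[0.52,0.7]$ and is negative at $0.7$. So $D$ is least at $g=1/3$, where
$$3D=0.125-1.13a+2.4a^2-1.03a^3.$$
This increases on $[0.52,0.7]$ and exceeds $0.04$ at $0.52$.

Thus $D>0$ in every case, a contradiction.

## 4. Few heavy vertices: $a<0.52$

### 4.1. Normalisation

Define $\lambda,w_v>0$ and $\varphi_v$ by
$$e(H)=\tfrac32\lambda^3,\qquad d(v)=\tfrac32\lambda^2w_v^2,\qquad\varphi_v=\min(1,w_v).$$
For a function $f$ on the vertices, write $\langle f\rangle=\frac1{3\lambda}\sum_vf_v$. Then $\langle w^2\rangle=1$ and
$$n^2/\lambda^2\to9^{2/3}<4.327.\tag{7}$$
Put $b=1.082$. For large $n$, Lemma 3 and $a<0.52$ give
$$w_v\le1.201,\qquad w_v^2\le0.962\ \ (v\notin U),\qquad |U|\le b\lambda,\qquad\langle w^2\mathbf 1_U\rangle\le0.52.\tag{8}$$
In particular,
$$\Phi:=\langle\varphi^2\rangle\ge0.48+0.52/1.201^2>0.84.$$
Set $\kappa_v=\frac12(1-0.962/w_v^2)$ if $w_v>1$, and $\kappa_v=0$ otherwise. Both $\kappa_v$ and $\kappa_v/w_v$ are nondecreasing in $w_v$ on our range, so
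$$\kappa_v<1/6,\qquad\kappa_v/w_v<0.139.\tag{9}$$

### 4.2. Random order with displacement

Let $G_v(t)$ be the subgraph of the link of $v$ induced by the vertices arriving before time $t$. Call $G_v(t)$ *repairable* if it has an edge and all its edges contain a common vertex outside $U$. Put
$$Q_v(t)=\Pr(G_v(t)\text{ has no edge}),\qquad P_v(t)=\Pr(G_v(t)\text{ is repairable}).$$

For every $v$ with $\tau_v\le71.5/(\lambda w_v)$, do the following.

- If $G_v(\tau_v)$ has no edge, accept $v$.
- If $w_v>1$ and $G_v(\tau_v)$ is repairable, accept $v$ and mark one vertex outside $U$ that lies in all edges of $G_v(\tau_v)$.

Let $I$ be the set of accepted, unmarked vertices. It is independent: if the last vertex of an edge is accepted, then another vertex of that edge is marked.

By (8), a vertex marked by $v$ has degree at most $(1-2\kappa_v)d(v)$. All the times involved are uniformly $o(1)$, by Lemma 3(b). Hence
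$$\mathbb E\,d(I)\ge(1-o(1))\sum_vd(v)\int_0^{71.5/(\lambda w_v)}\bigl(Q_v(t)+2\kappa_vP_v(t)\bigr)\,dt.\tag{10}$$

**Lemma 5.** For all $v$ and $t>0$,
$$2P_v(t)\ge(e^t-1)\bigl(-Q_v'(t)-|U|Q_v(t)\bigr),\tag{11}$$
$$-\log Q_v(t)\le\sum_u\int_0^t\frac{c(u,v)s}{1+c(u,v)s}\,ds.\tag{12}$$

*Proof.* Each vertex has arrived by time $t$ with probability $p=1-e^{-t}$. For $u\ne v$, let $\pi_u$ be the probability that the arrived vertices other than $u$ span no link edge, but do span one together with $u$.

Differentiating the product measure gives $-Q_v'=(1-p)\sum_u\pi_u$. Also $(1-p)\pi_u\le Q_v$.

The probability that $G_v(t)$ has an edge and all its edges contain $u$ is $p\pi_u$. At most two vertices $u$ have this property at once. Thus
$$2P_v\ge p\sum_{u\notin U}\pi_u\ge\frac p{1-p}\bigl(-Q_v'-|U|Q_v\bigr),$$
which is (11).

For (12), apply (2) to the link with $y=e^t-1$. Writing $c=c(u,v)$, we obtain
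$$-\log Q_v(t)\le\sum_u\Bigl(t-\frac{\log(1+(c+1)(e^t-1))}{c+1}\Bigr).$$
Each summand vanishes at $t=0$ and has derivative $cp/(1+cp)\le ct/(1+ct)$. ∎

Fix $v$, drop its subscript, and put $\hat Q(z)=Q_v(z/(\lambda w))$. Let $\psi(z)=z$ on $[0,6.5]$, and let $\psi$ decrease linearly to $0$ on $[6.5,71.5]$.

Since $P_v\ge0$, $e^t-1\ge t$ and $0\le\psi(z)\le z$, inequality (11) implies
$$2P_v\bigl(z/(\lambda w)\bigr)\ge\psi(z)\bigl(-\hat Q'(z)-(b/w)\hat Q(z)\bigr).$$
Integrating by parts, the integral in (10) is at least
$$\frac1{\lambda w}\int_0^{71.5}\bigl(1+\kappa(\psi'-b\psi/w)\bigr)\hat Q\,dz.$$
By (9), the weight multiplying $\hat Q$ is at least $1-\frac1{60}-0.139\cdot6.5\,b>0$. We may therefore discard the range $z>6.5$. This gives
$$\mathbb E\,d(I)\ge(1-o(1))\tfrac32\lambda^2\langle h\rangle,\qquad h_v=3w\int_0^{6.5}\bigl(1+\kappa(1-bz/w)\bigr)\hat Q(z)\,dz,\tag{13}$$
and the weight in the last integral is positive.

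### 4.3. Reduction to one variable

Let $q(z)=(1+z)^3e^{-3z}$, and define
$$f_1(z)=\int_0^z\frac{s^2\,ds}{1+s},\qquad f_2(z)=\int_0^z\frac{s^2\,ds}{(1+s)^2},\qquad f_3(z)=\int_0^z\frac{s^3\,ds}{(1+s)^2}.$$
Then $f_1=f_2+f_3$ and $-\log q=\frac32z^2-3f_1$. Define the link averages
$$\mu_v=\frac{\sum_uc(u,v)\varphi_u}{2d(v)},\qquad\nu_v=\frac{\sum_uc(u,v)\varphi_u^2}{2d(v)}.$$

For $y\ge0$ and every real $\beta$,
$$\frac y{1+y}\le(1-\beta)^2y+\beta^2,$$
since the difference is $(1+y)\bigl(\beta-\frac y{1+y}\bigr)^2$.

Rescale time in (12) by $\lambda w$, and apply this inequality with $y=c(u,v)s/(\lambda w)$ and $\beta=\varphi_uws/(1+s)$. As $2d(v)=3\lambda^2w^2$, we get
$$-\log\hat Q\le\tfrac32z^2-6w\mu f_1+3w^2\nu f_3+3w\Phi f_2.$$
By (3),
$$\hat Q\ge q\,\bigl(1-3f_1+6w\mu f_1-3w^2\nu f_3-3w\Phi f_2\bigr).\tag{14}$$

Define the constants
$$A=3\int_0^{6.5}q(1-3f_1)\,dz,\qquad B_i=9\int_0^{6.5}qf_i\,dz.$$
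Define $A^*$ and $B_i^*$ in the same way with $zq$ in place of $q$. For $X\in\{A,B_1,B_2,B_3\}$, put
$$\tilde X=X+\kappa(X-bX^*/w).$$
Then (13) and (14) give
$$h_v\ge\tilde Aw+2\tilde B_1w^2\mu-\tilde B_3w^3\nu-\tilde B_2w^2\Phi.\tag{15}$$

**The constants.** The corresponding integrals over $[0,\infty)$ have closed forms. They follow by integration by parts from
$$\int_z^\infty q=e^{-3z}\Bigl(\frac{(1+z)^3}3+\frac{(1+z)^2}3+\frac{2(1+z)}9+\frac2{27}\Bigr),$$
$$\int_z^\infty sq(s)\,ds=\frac13\Bigl((1+z)q(z)+\int_z^\infty q\Bigr).$$
Let $\theta=\int_0^\infty e^{-3z}(1+z)^{-1}dz=e^3E_1(3)=0.262083\ldots$, where $E_1$ is the exponential integral. The values over $[0,\infty)$ are as follows.

| Constant | Closed form | Value | Constant | Closed form | Value |
|---|---|---|---|---|---|
| $B_1$ | $\frac{38}{27}+\frac23\theta$ | $1.58213$ | $B_1^*$ | $\frac{184}{81}+\frac13B_1$ | $2.79898$ |
| $B_2$ | $\frac{10}9-\frac43\theta$ | $0.76167$ | $B_2^*$ | $\frac{26}{27}+\frac13B_2$ | $1.21685$ |
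| $B_3$ | $B_1-B_2$ | $0.82046$ | $B_3^*$ | $B_1^*-B_2^*$ | $1.58213$ |
| $A$ | $\frac{26}9-B_1$ | $1.30676$ | $A^*$ | $\frac{53}{27}-B_1^*$ | $-0.83602$ |

The tails beyond $6.5$ are small. There $f_i\le z^2/2$, and $z^kq(z)$ has logarithmic derivative below $-2.1$ for $k\le3$. Also $q(6.5)<1.44\cdot10^{-6}$. Hence the true unstarred constants are within $1.5\cdot10^{-4}$ of the tabulated values, and the starred ones are within $10^{-3}$.

In particular $B_i^*>1.5B_i$. Since $b/w>0.9$ and the weight in (13) is positive,
$$0\le\tilde B_i\le B_i\qquad(i=1,2,3).\tag{16}$$

Define
$$R(w)=\begin{cases}A/w+2B_1w-B_3w^3-B_2,&0<w\le1,\\[2pt] \tilde A/w+2\tilde B_1-\tilde B_3w-B_2/w^2+0.84(B_2-\tilde B_2),&1<w\le1.201.\end{cases}$$

**Lemma 6.** $\langle h\rangle\ge\langle w^2R(w)\rangle$.

*Proof.* We claim that every vertex satisfies
$$h_v\ge w^2R(w)+2B_1w^2(\mu-\varphi)+B_3w^2(\varphi^3-\varphi\nu)+B_2(\varphi^2-w^2\Phi).\tag{17}$$
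For $w\le1$, the right sides of (15) and (17) are equal. For $w>1$, the first exceeds the second by
$$w^2\Bigl[2(B_1-\tilde B_1)(1-\mu)-(B_3-w\tilde B_3)(1-\nu)+(B_2-\tilde B_2)(\Phi-0.84)\Bigr].$$
This is nonnegative. Indeed, $\Phi\ge0.84$ and $0\le1-\nu\le2(1-\mu)$, while (16) and $f_1=f_2+f_3$ give
$$B_3-w\tilde B_3\le B_3-\tilde B_3\le B_1-\tilde B_1.$$

Now sum (17) over $v$. Symmetry of $c(u,v)$ gives $\langle w^2\mu\rangle=\langle w^2\varphi\rangle$. Symmetry and the inequality $\varphi_v\varphi_u^2\le\frac13\varphi_v^3+\frac23\varphi_u^3$ give $\langle w^2\varphi\nu\rangle\le\langle w^2\varphi^3\rangle$. Finally, $\langle\varphi^2-w^2\Phi\rangle=0$. ∎

**Lemma 7.** We have $R(w)\ge2.899$ for $w\le0.981$, and $R(w)\ge2.875$ for all $w\le1.201$.

*Proof.* On $(0,1]$,
$$R'(w)=2B_1-A/w^2-3B_3w^2\le2B_1-2\sqrt{3AB_3}<0.$$
The tabulated constants give $R(0.981)=2.8999\ldots$ and $R(1)=2.8888\ldots$, each with error less than $0.0008$. This proves both claims for $w\le1$.

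For $w>1$, write $R=R_0+\kappa\Gamma$, where
$$R_0=A/w+2B_1-B_3w-B_2/w^2,$$
$$\Gamma=-\frac{bA^*}{w^2}+\frac{A-2bB_1^*+0.84bB_2^*}{w}+2B_1+bB_3^*-0.84B_2-B_3w.$$
Using the tabulated constants changes $R_0$ by less than $0.0008$ and $\Gamma$ by less than $0.006$. With those constants,
$$\Gamma\approx0.9046w^{-2}-3.6443w^{-1}+4.2363-0.8205w.$$
The resulting formulas for $R_0$ and $\Gamma$, and the formula for $\kappa$, all have negative second derivative on $[1,1.201]$. Their endpoint values are:

| $w$ | $R_0$ | $\Gamma$ | $\kappa$ |
|---|---|---|---|
| $1$ | $2.8888\ldots$ | $0.676\ldots$ | $0.019$ |
| $1.201$ | $2.7388\ldots$ | $0.843\ldots$ | $0.1665\ldots$ |

Put $s=w-1$. By concavity, and allowing for the errors above,
$$R_0\ge2.888-0.75s,\qquad\Gamma\ge0.665+0.85s,\qquad\kappa\ge0.019+0.73s.$$
Therefore
$$R\ge2.9006-0.2484s+0.6205s^2\ge2.9006-\frac{0.2484^2}{4\cdot0.6205}>2.875.\qquad∎$$

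By (8), every vertex outside $U$ has $w\le0.981$, and these vertices contribute at least $0.48$ to $\langle w^2\rangle=1$. Lemmas 6 and 7 give
$$\langle h\rangle\ge0.48\cdot2.899+0.52\cdot2.875>2.886.$$
By (13), $\mathbb E\,d(I)\ge(4.329-o(1))\lambda^2$. But Lemma 4 and (7) give $\mathbb E\,d(I)\le(4.327+o(1))\lambda^2$. This contradiction completes the proof of Theorem 2. ∎

## 5. Proof of Theorem 1

We may assume $0<\varepsilon<1$. Suppose there are counterexamples $H$ for a sequence $r\to\infty$. Delete isolated vertices, so that $|V(H)|=O(r^3)$.

**Step 1: $H$ has a clique on $(2-o(1))r$ vertices.**

Otherwise, along a subsequence, all cliques have at most $(2-2\gamma)r$ vertices for some fixed $\gamma>0$. Repeatedly remove an independent set meeting as many edges as possible, and track $n=(6e(H'))^{1/3}$ for the current 3-graph $H'$.

Initially $n\le(2+o(1))r$. Removing at least $\alpha n^2$ edges decreases $n$ by at least $2\alpha$, by concavity of the cube root.

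While $n\ge(2-\gamma)r$, Theorem 2 with $\eta=\gamma/2$ shows that each step decreases $n$ by at least $2(1+\delta)$. Afterwards, for any fixed $\rho\in(0,1)$, inequality (1) shows that each step decreases $n$ by at least $2(1-\rho)$, until only $O_\rho(1)$ edges remain. Hence
$$\chi(H)\le\frac{\gamma r}{2(1+\delta)}+\frac{(2-\gamma)r}{2(1-\rho)}+o(r).$$
For small $\rho$ this is less than $r$, a contradiction.

So $H$ has a clique $C$ with $(2-o(1))r\le|C|\le2r$, and only $o(r^3)$ edges are not contained in $C$. We now construct an $r$-colouring of $H$.

**Step 2: vertices of large degree.**

Call a vertex outside $C$ *small* if its degree is at most $r^2/16$, and *large* otherwise. There are $o(r)$ large vertices. Call a large vertex *full* if at most $\varepsilon r^2/12$ pairs in $C$ fail to form an edge with it, and *loose* otherwise.

Let $X$ consist of $C$ and the full vertices. Put $s=\max(0,|X|-2r)=o(r)$. We claim that $X$ contains $s$ disjoint independent triples.

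For $s=1$, this holds because $H$ has no clique on $2r+1$ vertices. For $s\ge2$, the number of independent triples in $X$ is at least
$$\binom{2r+s}3-\binom{2r+1}3-(2-\varepsilon)r^2\ge(2s-4+\varepsilon)r^2\ge\frac{\varepsilon sr^2}{2}.$$
Each vertex of $X$ lies in at most $\varepsilon r^2/12+o(r^2)\le\varepsilon r^2/6$ of these triples. So any one of them meets at most $\varepsilon r^2/2$ of them, and a greedy choice proves the claim.

Next, for each loose vertex in turn, choose an unused pair in $C$ that forms an independent triple with it. This is possible because there are more than $\varepsilon r^2/12$ candidate pairs, and the $o(r)$ used vertices exclude only $o(r^2)$ of them.

Let $\ell$ be the number of loose vertices. Give each of the $s+\ell$ chosen triples its own colour, and never use these colours again. There remain $r'=r-s-\ell=(1-o(1))r$ colours. The set $X'$ of uncoloured vertices of $X$ satisfies
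$$|X'|=|X|-3s-2\ell\le2r'.$$

**Step 3: the remaining vertices.**

Choose a uniformly random injection $X'\to[r']\times\{1,2\}$, and colour each vertex by its first coordinate. No colour is used more than twice on $X'$.

Now process the small vertices in a fixed order. One of the $r'$ colours is *forbidden* at $v$ if both vertices of some pair in the link of $v$ already have that colour. If more than $r/3$ colours are forbidden, stop. Otherwise give $v$ a uniformly random colour that is not forbidden; there are at least $r/2$ choices. If the process never stops, it produces a proper $r$-colouring.

Put $t=\lfloor r/12\rfloor$. Any $t$ prescribed disjoint pairs all become monochromatic in the $r'$ remaining colours with probability at most $(2/r)^t$. To see this, suppose $j$ of them lie in $X'$. These are all monochromatic with probability
$$\prod_{i=0}^{j-1}\frac1{2r'-1-2i}\le(2/r)^j.$$
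Each other pair becomes monochromatic with conditional probability at most $2/r$ when its later vertex is coloured.

Fix a small vertex $v$. Let $Z$ count the ordered $t$-tuples of disjoint pairs in its link that become monochromatic in the $r'$ remaining colours. Then
$$\mathbb EZ\le(r^2/16)^t(2/r)^t=(r/8)^t.$$
If the process stops at $v$, its link contains more than $r/3$ monochromatic pairs of distinct colours. These pairs are disjoint, so
$$Z\ge(r/3-t)^t\ge(r/4)^t.$$
By Markov's inequality, the process stops at $v$ with probability at most $2^{-t}$.

There are $O(r^3)$ vertices, so with positive probability the process never stops. Thus $\chi(H)\le r$, a contradiction. ∎
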